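\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ol}{\overline}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bb}{\mathbf b}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{art}[theorem]{}

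\begin{document}

\title{Equidistribution beyond the places of an adelic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a quasi-projective variety over a proper adelic curve, points that are small for a single height equidistribute at every non-archimedean absolute value controlled by the height of the field, whether or not it occurs in the product formula. Over function fields this extends a theorem of Biswas and Cai, under the same hypotheses, to all divisorial and all Abhyankar valuations. Over finitely generated fields the range is optimal even for points of height exactly zero, which disproves the revised equidistribution conjecture of Yuan and Zhang. We also disprove their conjecture on preperiodic points in positive characteristic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a field with a product formula, $U$ a quasi-projective variety of dimension $d\geq1$ over $K$, and $h_{\ol L}$ the height attached to a metrized line bundle $\ol L$ on $U$. A non-trivial absolute value $v$ of $K$ defines an analytic space $U_v^\an$, and the Galois orbit of $x\in U(\ol K)$ defines a probability measure $\mu_{x,v}$ on it. An equidistribution theorem states that the measures $\mu_{x_m,v}$ converge when $(x_m)$ is a generic net with
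\begin{equation}\label{eq:small}
\lim_m h_{\ol L}(x_m)=\frac{(\ol L^{d+1}\mid U)_S}{(d+1)\deg_{\widetilde L}(U)}.
\end{equation}
The height is an integral over a family $\Omega$ of absolute values, which makes $K$ an adelic curve $S=(K,\Omega,\mathcal A,\nu)$ in the sense of \cite{CM20}. For a global field, $\Omega$ contains every $v$ up to equivalence. For the function field of a polarized variety $T$ of dimension at least two, $\Omega$ consists of the prime divisors of $T$. It misses even the exceptional divisor of the blow-up of a point.

Over number fields, the theorem is due to Szpiro--Ullmo--Zhang \cite{SUZ97}, Chambert-Loir \cite{CL06} and Yuan \cite{Yua08} for projective $U$, and to Yuan--Zhang \cite{YZ26} in general.

Over function fields and for $v\in\Omega$, the projective case was proved by Gubler \cite{Gub08}, and by Faber \cite{Fab09} when $T$ is a curve. The quasi-projective case is due to Yuan--Zhang when $T$ is a curve, and to Biswas--Cai \cite[Theorem~1]{BC26} for any $T$. The latter allow $\ol L$ to be relatively nef, provided that it agrees with a nef bundle outside finitely many places. Following Moriwaki \cite{Mor00}, Chen--Moriwaki \cite{CM24} treated projective varieties over general adelic curves. Their theorem applies to an individual $v$ when $v$ is a point of $\Omega$ of positive mass.

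For finitely generated $K$, Yuan and Zhang conjectured equidistribution at \emph{every} $v$, for nef $\ol L$ and sequences satisfying \eqref{eq:small} for \emph{all} polarizations of $K$. Guo--Shang--Yang--Yuan \cite{GSYY26} proved this at fully transcendental valuations and gave a counterexample over $\Q(t)$. The published version \cite[Conjecture~5.4.1]{YZ26} was revised accordingly. It takes $U$ projective and requires the vector-valued heights $\mathfrak h_{\ol L}(x_m)$ to converge to $\mathfrak h_{\ol L}(U)$ inside a finite-dimensional space; see \cite[\S1.2]{GSYY26}.

Here we keep the hypothesis of Biswas and Cai, which involves one polarization only, and determine the absolute values at which it forces convergence. We say that $v$ is \emph{controlled} (by $S$) if there is a constant $C$ such that
\[
\log^+|a|_v\leq C\,h(a)\quad\text{for all }a\in K^\times,\qquad\text{where }h(a)=\int_\Omega\log^+|a|_\omega\,\nu(d\omega).
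\]
Over a function field, all divisorial valuations, and more generally all Abhyankar valuations, are controlled (Proposition~\ref{prop:abh}). We call a net \emph{small} if its heights converge to a limit of heights of projective approximations of $\ol L$ (Definition~\ref{def:small}). This follows from \eqref{eq:small} for the bundles considered in \cite{BC26}, and for relatively ample bundles on projective varieties.

\begin{mainthm}[Theorems~\ref{thm:exist} and~\ref{thm:limit}]\label{A}
Let $S$ be a proper adelic curve. Let $\ol L$ be a relatively nef compactified $S$-metrized line bundle on $U$ with $\deg_{\widetilde L}(U)>0$, and let $(x_m)$ be a generic small net. For every non-trivial non-archimedean controlled absolute value $v$ of $K$ there is a probability measure $\mu_v$ on $U_v^\an$, independent of the net, such that
\[
\lim_m\mu_{x_m,v}(f)=\mu_v(f)\qquad\text{for all }f\in C_c(U_v^\an).
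\]
If $v\in\Omega$ has positive mass, then $\mu_v=c_1(\ol L_v)^d/\deg_{\widetilde L}(U)$.
\end{mainthm}

The last sentence contains \cite[Theorem~1]{BC26}. For $v\notin\Omega$ the data include no metric at $v$, so the existence of a limit is the main assertion. Even when $\ol L$ comes from a nef adelic line bundle of Yuan--Zhang, which does have a metric at $v$, the limit need not be the measure of that metric (Example~\ref{ex:nonflat}). Theorem~\ref{thm:limit} identifies $\mu_v$ for canonical heights of polarized dynamical systems, and for ample models that are flat over the centre of $v$. We do not have a formula for $\mu_v$ in complete generality.

The usual variational argument perturbs the metric at $v$, and is not available here. We compare two nets with each other instead.

\begin{mainthm}[Theorem~\ref{thm:quant}]\label{B}
Let $\ol L$ be a relatively ample adelic line bundle on a projective variety $X$ of dimension $d$, and let $v$ be as in Theorem~\ref{A}, with constant $C$. Let $f=\log(\max_i|s_i|_v/\max_i|t_i|_v)$, where $(s_i)$ and $(t_i)$ are finite generating families of sections of a line bundle $M$. If the heights of two generic nets have upper limit at most $h_{\ol L}(X)+\eta$, with $\eta\geq0$, then
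\[
\limsup_m\mu_{x_m,v}(f)-\liminf_m\mu_{y_m,v}(f)\leq\Bigl(8dC\,\frac{L^{d-1}\cdot M}{L^d}\,\osc(f)\,\eta\Bigr)^{1/2}.
\]
\end{mainthm}

The proof uses cross-ratios of Vandermonde determinants evaluated at points of the two nets. These are elements of $\ol K$ of small height, so their size at $v$ is bounded. A lemma of linear algebra converts this bound into the inequality.

Determinants appear in the same role in the work of Baker--Rumely \cite{BR06} and Favre--Rivera-Letelier \cite{FRL06} on $\P^1$, and in the theory of Fekete points \cite{BBW11,BE21,BGM22}. Passing to invariants to eliminate the metric is the idea behind heights on GIT quotients \cite{Bur92}. The product of the height gap with $L^{d-1}\cdot M/L^d$ is close to the quantity in the criterion of Balla\"y--Sombra \cite{BS24}.

Our remaining results show that no stronger condition on vector-valued heights can enlarge the range of $v$.

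\begin{mainthm}[Theorem~\ref{thm:zero}]\label{C}
Let $K$ be finitely generated over $k$, where $k$ is $\Z$ or a field, and fix an ample polarization of $K$. Let $v$ be an absolute value of $K$, trivial on $k$ if $k$ is a field, which is not controlled. Then there are a nef adelic line bundle $\ol L$ on $\P^1_K$ extending $\OO(1)$ and a generic sequence $(x_m)$ such that $\mathfrak h_{\ol L}(x_m)=\mathfrak h_{\ol L}(\P^1)=0$ for all $m$, but $\mu_{x_m,v}$ does not converge.
\end{mainthm}

Hence the revised conjecture is false in every characteristic. For example, it fails at every archimedean absolute value of a finitely generated field of positive transcendence degree over $\Q$. Yuan and Zhang state the case of preperiodic points as a separate conjecture \cite[\S1.4.2]{YZ26}. It is false as well.

\begin{mainthm}[Theorem~\ref{thm:prep}]\label{D}
Let $K=\ol{\mathbb F}_p(s,t)$, let $q\geq3$ be a power of $p$, and let $\varphi$ be the endomorphism of $\P^2_K$ given by
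\[
\varphi(y,z)=(y^q-y,\ z^q+sy+ty^2).
\]
There are a discrete valuation $v$ of $K$ and a generic sequence of preperiodic points whose Galois orbits do not equidistribute at $v$ for the canonical measure of $\varphi$.
\end{mainthm}

This example relies on inseparability, and does not decide the conjecture on preperiodic points in characteristic zero.

\subsection*{Organization of the paper}
Section~\ref{sec:curves} studies controlled absolute values. Section~\ref{sec:bundles} collects what we need about metrized line bundles. Section~\ref{sec:cross} contains the local and global estimates for cross-ratios. Theorems~\ref{A} and~\ref{B} are proved in Section~\ref{sec:equi}, and Theorems~\ref{C} and~\ref{D} in Section~\ref{sec:fail}.

\subsection*{Notation}
Varieties over $K$ are geometrically integral, and line bundles are written additively. We put $\log^+t=\log\max\{1,t\}$, $\mu(f)=\int f\,d\mu$ and $\osc(f)=\max f-\min f$. A net in $U(\ol K)$ is \emph{generic} if it eventually leaves every proper closed subset of $U$. The terms indexed by any cofinal set are then Zariski dense in $U_{\ol K}$.

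\section{Adelic curves and controlled absolute values}\label{sec:curves}

\subsection{Adelic curves}

\begin{art}
We fix a proper adelic curve $S=(K,\Omega,\mathcal A,\nu)$. Thus $(\Omega,\mathcal A,\nu)$ is a measure space parametrizing absolute values of $K$, and $\omega\mapsto\log|a|_\omega$ is integrable with integral $0$ for each $a\in K^\times$. As in \cite{CM24}, we assume that $K$ is countable or $\mathcal A$ is discrete, and that the archimedean members of $\Omega$ extend the usual absolute value of $\Q$. They form a set of finite measure $\kappa$.

Let $K'/K$ be a finite normal extension and $v$ any absolute value of $K$. We write $\E_{w|v}$ for the arithmetic mean over the extensions $w$ of $v$ to $K'$. A point $x\in U(K')$ gives points $x_w\in U_v^\an$, and $\mu_{x,v}(f)=\E_{w|v}f(x_w)$. For $\bb=(b_1,\dots,b_N)\in K'^N$ put
\[
\lambda_\bb(v)=\E_{w|v}\log\max\{1,|b_1|_w,\dots,|b_N|_w\},\qquad h(\bb)=\int_\Omega\lambda_\bb\,d\nu.
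\]
These quantities do not depend on $K'$. For $a\in K^\times$ we have $h(a)=h(a^{-1})$.
\end{art}

\begin{example}\label{ex:fg}
Let $k$ be a field or $\Z$. Let $T$ be a normal integral scheme of dimension $\delta\geq1$, projective and flat over $k$, with function field $K$. Let $\ol H$ be an ample line bundle on $T$, hermitian and arithmetically ample if $k=\Z$. These data define a proper adelic curve; see \cite{Mor00} and \cite[\S3.2]{CM20}. When $k$ is a field, which we call the \emph{function field case}, $\Omega$ is the set of prime divisors of $T$, with $|a|_\omega=e^{-\ord_\omega(a)}$ and $\nu(\omega)=H^{\delta-1}\cdot\omega$.

For $a\in K^\times$, take a normal birational model of $T$ on which $a$ is a morphism to $\P^1_k$. Let $\ol P_a$ be the pull-back of the divisor $[\infty]$, which carries the Green function $\log^+|z|$ if $k=\Z$. Then $\ol P_a$ is effective and nef, and $h(a)=\ol P_a\cdot\ol H^{\delta-1}$.
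\end{example}

\subsection{Controlled absolute values}

\begin{definition}
Let $\Omega'\in\mathcal A$. An absolute value $v$ of $K$ is \emph{controlled by $\Omega'$ with constant $C$} if
\[
\log^+|a|_v\leq C\int_{\Omega'}\log^+|a|_\omega\,\nu(d\omega)\qquad\text{for all }a\in K^\times.
\]
When $\Omega'=\Omega$ we simply say that $v$ is \emph{controlled}.
\end{definition}

A point $v\in\Omega$ of positive mass is controlled with constant $1/\nu(v)$. In the function field case, the notion is modelled on the valuations of linear growth of \cite{BKMS15}.

\begin{lemma}\label{lem:liou}
Let $v$ be non-archimedean and controlled by $\Omega'$ with constant $C$. Then for every $\bb\in\ol K^N$,
\[
\lambda_\bb(v)\leq C\int_{\Omega'}\lambda_\bb\,d\nu+C\kappa\log(N+1).
\]
\end{lemma}

\begin{proof}
Let $K'/K$ be normal of degree $D$ and contain the $b_i$. Consider the polynomial $P=\mathrm N_{K'/K}(1+\sum_i b_iT_i)\in K[T_1,\dots,T_N]$. By Gauss's lemma, some coefficient $a$ of $P$ satisfies $\log|a|_v=D\lambda_\bb(v)$. Expanding the norm as a product gives $\log^+|a|_\omega\leq D\lambda_\bb(\omega)$ for non-archimedean $\omega$. For archimedean $\omega$ the same bound holds after adding $D\log(N+1)$. Apply the definition to $a$.
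\end{proof}

The next statement is a form of Izumi's inequality.

\begin{proposition}\label{prop:abh}
In the function field case, every Abhyankar valuation $v$ of $K/k$ of rank one is controlled.
\end{proposition}

\begin{proof}
There is a transcendence basis $t_1,\dots,t_\delta$ of $K/k$ such that the restriction $v_0$ of $v$ to $K_0=k(t_1,\dots,t_\delta)$ is monomial. Hence $|\log|P|_{v}|=O(\deg P)$ for non-zero polynomials $P$ in the $t_i$. So $v_0$ is controlled for the height $h_0$ of $(\P^\delta,\OO(1))$, say with constant $C_0$. For $a\in K^\times$, Lemma~\ref{lem:liou} and the projection formula give
\[
\log^+|a|_v\leq[K:K_0]\,\lambda_a(v_0)\leq C_0[K:K_0]\,h_0(a)=C_0\,P_a\cdot H_0^{\delta-1},
\]
where $H_0$ is the pull-back of $\OO(1)$ to a fixed birational model of $T$. Choose $l$ such that $lH-H_0$ has a non-zero section on this model. As $P_a$, $H$ and $H_0$ are nef, $P_a\cdot H_0^{\delta-1}\leq l^{\delta-1}h(a)$.
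\end{proof}

\begin{lemma}\label{lem:local}
In the function field case, let $v$ be controlled, with centre $\xi\in T$. Then $v$ is controlled by the set $\Omega_\xi$ of prime divisors containing $\xi$.
\end{lemma}

\begin{proof}
The centre exists because $h$ vanishes on $k^\times$, so that $v$ is trivial on $k$. Choose a finite surjective morphism $\pi\colon T\to\P^\delta_k$ with $\pi^*\OO(1)=lH$, and a coordinate $Z_0$ not vanishing at $\pi(\xi)$. For $\omega\in\Omega_\xi$, the hypersurface $\pi(\omega)$ has an equation $G$ of degree at most $l^{\delta-1}\nu(\omega)$. The function $g_\omega=\pi^*(G/Z_0^{\deg G})\in\OO_{T,\xi}$ vanishes along $\omega$, and $h(g_\omega)\leq l^\delta(H^\delta)\nu(\omega)$.

Let $a\in K^\times$, and let $n_\omega=\log^+|a|_\omega$ be its order of pole along $\omega$. By normality, $a\prod_{\omega\in\Omega_\xi}g_\omega^{n_\omega}$ lies in $\OO_{T,\xi}$. Therefore
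\[
\log|a|_v\leq\sum_{\omega\in\Omega_\xi} n_\omega\log|g_\omega^{-1}|_v\leq Cl^\delta(H^\delta)\sum_{\omega\in\Omega_\xi}\nu(\omega)n_\omega.\qedhere
\]
\end{proof}

\begin{remark}\label{rmk:not}
Assume $\delta\geq2$ in Example~\ref{ex:fg}. If $k$ is a field, a valuation induced by a $k$-embedding $K\subset k((s))$ is not controlled. Indeed, take algebraically independent $t_1,t_2\in K\cap k[[s]]$. Some non-zero polynomial of degree at most $n$ in $t_1,t_2$ vanishes to order at least $n^2/2$, and its height is $O(n)$.

If $k=\Z$, no archimedean $v$ is controlled. For transcendental $t$ with $|t|_v\leq1$, the box principle gives a non-zero $P\in\Z[t]$ of degree at most $n$, with coefficients bounded by $e^n$, such that $\log|P|_v\leq-cn^2$. Here $c>0$ is fixed and $n$ is large. Again $h(P)=O(n)$.
\end{remark}

\section{Compactified metrized line bundles}\label{sec:bundles}

In Sections~\ref{sec:bundles}--\ref{sec:equi}, $v$ denotes a non-trivial non-archimedean absolute value of $K$.

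\subsection{Projective varieties}

\begin{art}\label{art:proj}
Let $X$ be a projective variety of dimension $d\geq1$, and $\ol L$ an adelic line bundle on $X$ in the sense of \cite{CM20}. The height of $x\in X(K')$ is
\[
h_{\ol L}(x)=-\int_\Omega\E_{w|\omega}\log\|s\|_w\,\nu(d\omega),
\]
where $s$ is any non-zero element of the fibre of $L$ at $x$. For a non-zero global section $s$, the function $\omega\mapsto\log\|s\|_{\sup,\omega}$ is integrable. Hence $h_{\ol L}$ is bounded below on a dense open subset when $L$ is big.

We call $\ol L$ \emph{relatively ample} if $L$ is ample and all its metrics are semipositive. We then put $h_{\ol L}(X)=(\ol L^{d+1}\mid X)_S/((d+1)L^d)$.

For ample $L$, write $V_n=H^0(X,nL)$ and $r_n=\dim V_n$. A basis $e_1,\dots,e_{r_n}$ of $V_n$ defines a section
\[
\det(\bx)=\det\bigl(e_a(x_i)\bigr)_{i,a}
\]
of $(nL)^{\boxtimes r_n}$ on $X^{r_n}$. A tuple $\bx$ is \emph{unisolvent} if $\det(\bx)\neq0$. Every Zariski dense subset of $X(\ol K)$ contains a unisolvent tuple. For a tuple of points with values in a valued extension of $(K,v)$, we put $\delta_\bx(f)=r_n^{-1}\sum_if(x_i)$ for $f\in C(X_v^\an)$.
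\end{art}

\begin{art}
We use three known results.

\emph{Hilbert--Samuel formula} (Chen--Moriwaki \cite{CM24}). Let $\ol L$ be relatively ample. Let $\|e_1\wedge\dots\wedge e_{r_n}\|_\omega$ be the infimum of $\prod_a\|e'_a\|_{\sup,\omega}$ over the bases $(e'_a)$ of $V_n\otimes K_\omega$ with the same exterior product as $(e_a)$. Its logarithm is integrable, and
\begin{equation}\label{eq:HS}
\lim_{n\to\infty}\frac{-1}{nr_n}\int_\Omega\log\|e_1\wedge\dots\wedge e_{r_n}\|_\omega\,\nu(d\omega)=h_{\ol L}(X).
\end{equation}

\emph{Siu's inequality} (\cite[Theorem~5.2.2]{YZ26}). For nef $\Q$-line bundles $L$ and $M$ on $X$, one has $\vol(L-M)\geq L^d-d\,L^{d-1}\cdot M$. The same inequality holds for nef hermitian line bundles on a projective arithmetic variety, with $d$ the absolute dimension; this case is due to Yuan \cite{Yua08}.

\emph{Equidistribution of Fekete points} (\cite[Corollary~D]{BGM22}). Let $L$ be ample, with a continuous semipositive metric at $v$. Let $\by_n\in(X^{r_n})_v^\an$ be a point at which $\|\det\|_v$ is maximal. Then $\delta_{\by_n}$ converges weakly to $\mu_{\ol L,v}\coloneqq c_1(\ol L_v)^d/L^d$.
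\end{art}

\begin{definition}
An \emph{elementary function of type $M$} on $X_v^\an$ is a function $\log(\max_i|s_i|_v/\max_i|t_i|_v)$, where $(s_i)$ and $(t_i)$ are finite families in $H^0(X,M)$, each generating the line bundle $M$.
\end{definition}

The following is a standard variant of Gubler's density theorem \cite[Theorem~7.12]{Gub98}.

\begin{lemma}\label{lem:dense}
Let $A$ be very ample. The rational multiples of the elementary functions of types $eA$, $e\geq1$, are dense in $C(X_v^\an)$.
\end{lemma}

\begin{proof}
They form a $\Q$-vector space which is stable under maxima and contains a non-zero constant. Since $K$ is dense in $K_v$, two distinct points of $X_v^\an$ are separated by some $|s/t|$, where $s,t\in H^0(X,eA)$ and $t$ vanishes at neither point. Adjoin to each of $s$ and $t$ a generating family of $eA$ multiplied by a sufficiently small element of $K^\times$. The resulting elementary function separates the two points. The lattice form of the Stone--Weierstrass theorem now applies.
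\end{proof}

\subsection{Quasi-projective varieties}

Fix a projective model $X_0\subset\P^N_K$ of $U$. Let $A=\OO(1)|_{X_0}$, and let $h_A\geq0$ be the naive height. Let $\ol L$ be a relatively nef compactified $S$-metrized $\Q$-line bundle on $U$, in the sense of \cite[\S7]{CG24} or \cite[3.3.6]{BC26}. We write $\widetilde L$ for its geometric part and assume $\deg_{\widetilde L}(U)>0$. The proofs use $\ol L$ only through the following definition.

\begin{definition}\label{def:small}
An \emph{approximation} of $\ol L$ is a net of relatively ample adelic $\Q$-line bundles $\ol L_j$ on projective varieties $X_j$, with birational morphisms $X_j\to X_0$, such that:
\begin{enumerate}
\item[(a)] $\theta_j\coloneqq(L_j^{d-1}\cdot A)/L_j^d$ converges to $\theta\coloneqq(\widetilde L^{d-1}\cdot A)/\widetilde L^d$;
\item[(b)] $|h_{\ol L_j}-h_{\ol L}|\leq\varepsilon_j(1+h_A)$ on a dense open subset depending on $j$, where $\varepsilon_j\to0$;
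\item[(c)] for each non-trivial non-archimedean $\omega\in\Omega$, the images of $\mu_{\ol L_j,\omega}$ on $X_{0,\omega}^\an$ converge weakly to $c_1(\ol L_\omega)^d/\deg_{\widetilde L}(U)$.
\end{enumerate}
A net $(x_m)$ in $U(\ol K)$ is \emph{small} if, for some approximation, $h_{\ol L}(x_m)$ and $h_{\ol L_j}(X_j)$ converge to the same real number.
\end{definition}

If $U$ is projective and $\ol L$ is relatively ample, the constant approximation shows that \eqref{eq:small} implies smallness.

\begin{lemma}\label{lem:bounded}
If $\ol L$ has an approximation, there are $c,c'>0$ such that $h_{\ol L}\geq c\,h_A-c'$ on a dense open subset of $U$.
\end{lemma}

\begin{proof}
Take a rational $c>0$ with $2cd(\theta+1)<1$, and $j$ with $\theta_j<\theta+1$ and $\varepsilon_j<c$. By Siu's inequality $L_j-2cA$ is big. So $h_{\ol L_j}-2c\,h_A$ is bounded below on a dense open subset, and we conclude by (b).
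\end{proof}

\begin{lemma}
In the function field case, assume that $\ol L$ belongs to the class $\widehat{\mathrm{Pic}}_{S,\Q}(U)^{\mathrm{nef},\mathrm{YZ}}_{\mathrm{rel\text{-}nef}}$ of \cite{BC26}. Then every generic net satisfying \eqref{eq:small} is small.
\end{lemma}

\begin{proof}
We claim that there is an approximation for which $h_{\ol L_j}(X_j)$ tends to the right-hand side of \eqref{eq:small}. This suffices, since Lemma~\ref{lem:bounded} then excludes the value $-\infty$.

Conditions (a)--(c) make sense for nets of relatively nef compactified bundles on dense open subsets of $U$, and they are preserved under iterated limits. They hold for $\ol L+\frac1j\ol A'$ when $\ol L$ is a model bundle and $\ol A'$ is an ample model bundle on the same projective model.

They also hold for a sequence converging in the boundary topology of a weak boundary divisor $\ol B$. In that case (a) is the continuity of geometric intersection numbers. Condition (b) holds because the heights differ by $o(1)h_{\ol B}$, and $h_{\ol B}=O(1+h_A)$ on a dense open subset. Condition (c) follows from \cite[Proposition~4.45]{CG24}, which gives the convergence of the measures and identifies their total masses with the degrees.

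After shrinking $U$, a nef bundle is such a limit of nef model bundles, and its self-intersection is the limit of theirs \cite[3.3.6 and Remark~3.3.8]{BC26}. So the claim holds for nef $\ol L$. It remains true when finitely many metrics are multiplied by constants.

In general, the metric $\|\cdot\|$ of $\ol L$ agrees outside a finite set $\Sigma\subset\Omega$ with a nef metric $\|\cdot\|'$ having the same geometric part. Let $\ol L^{(i)}$ carry the metric $\min\{\|\cdot\|,e^i\|\cdot\|'\}$. After shrinking $U$ and multiplying its metrics at $\Sigma$ by $e^{-i}$, this bundle is nef; see \cite[Lemma~10.3]{CG24} and \cite[3.3.12]{BC26}. So the claim holds for $\ol L^{(i)}$. By \cite[Lemma~3.3.13]{BC26}, $\ol L^{(i)}$ converges to $\ol L$ in a boundary topology, and the self-intersections converge. An iterated limit proves the claim.
\end{proof}

\section{Cross-ratios}\label{sec:cross}

In this section $X$ is projective of dimension $d$, $L$ is ample, and we use the notation of~\ref{art:proj}.

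\subsection{The local inequality}

For a matrix $\Theta$, let $\Theta_{J,I}$ be the submatrix with rows in $J$ and columns in $I$. The hypothesis of the next lemma says that $\Theta$ has small displacement rank; compare \cite{KKM79}.

\begin{lemma}\label{lem:matrix}
Let $\K$ be a non-archimedean valued field, $\Theta\in\mathrm{GL}_r(\K)$, and
\[
\Delta=\log\max_{\#I=\#J}\bigl|\det\Theta_{J,I}\cdot\det(\Theta^{-1})_{I,J}\bigr|.
\]
Let $P=\mathrm{diag}(a_i)$ and $Q=\mathrm{diag}(b_i)$ be invertible, with all $\log|a_i|$ and $\log|b_i|$ in an interval of length $\ell$. If $\Theta P-Q\Theta$ has rank at most $q\leq r$, then
\[
\Bigl|\sum_i\log|a_i|-\sum_i\log|b_i|\Bigr|\leq\Delta+q\ell.
\]
\end{lemma}

\begin{proof}
Put $G=\Theta^{-1}Q^{-1}\Theta P$. The matrix $G-1=\Theta^{-1}Q^{-1}(\Theta P-Q\Theta)$ has rank at most $q$. Hence
\[
\det(Z-G)=(Z-1)^{r-q}R(Z)
\]
with $R$ monic of degree $q$. Since $(Z-1)^{-1}\in\Z[[Z]]$, the leading coefficient $1$ of $R$ is an integral linear combination of the coefficients of $Z^0,\dots,Z^q$ in $\det(Z-G)$. So $|\mathrm{tr}\bigwedge^uG|\geq1$ for some $u\geq r-q$.

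By the Cauchy--Binet formula,
\[
\mathrm{tr}\textstyle\bigwedge^uG=\displaystyle\sum_{\#I=\#J=u}\det(\Theta^{-1})_{I,J}\,\det\Theta_{J,I}\,\frac{\prod_{i\in I}a_i}{\prod_{j\in J}b_j}.
\]
Thus $\sum_{j\in J}\log|b_j|-\sum_{i\in I}\log|a_i|\leq\Delta$ for some $I,J$ of cardinality $u$. The remaining $r-u\leq q$ pairs of terms contribute at most $q\ell$. This proves one inequality. For the other, replace $P,Q$ by their inverses, noting that $\Theta P^{-1}-Q^{-1}\Theta=-Q^{-1}(\Theta P-Q\Theta)P^{-1}$.
\end{proof}

\begin{definition}
Let $\bx,\by\in X(\K)^{r_n}$ be unisolvent, where $\K$ is an extension of $K$. Let $I,J\subset\{1,\dots,r_n\}$ have the same cardinality. Exchanging $(x_i)_{i\in I}$ with $(y_j)_{j\in J}$, in increasing order of the indices, turns $\bx,\by$ into tuples $\bx',\by'$. The \emph{cross-ratio} is
\[
\rho_{I,J}=\frac{\det(\bx')\det(\by')}{\det(\bx)\det(\by)}\in\K.
\]
It is a scalar because each point occurs once in the numerator and once in the denominator. Note that $\rho_{\emptyset,\emptyset}=1$. If $\K$ is valued, we put $\Delta(\bx,\by)=\log\max_{I,J}|\rho_{I,J}|$.
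\end{definition}

\begin{proposition}\label{prop:local}
Let $f$ be an elementary function of type $M$ on $X_v^\an$, let $\vartheta=(L^{d-1}\cdot M)/L^d$, and let $\varepsilon\in\Q_{>0}$. There is an infinite set of integers $n$ along which
\[
|\delta_\bx(f)-\delta_\by(f)|\leq\frac{\Delta(\bx,\by)}{\varepsilon nr_n}+\bigl(d\vartheta\varepsilon+o(1)\bigr)\osc(f)
\]
for all valued extensions $\K$ of $(K,v)$ and all unisolvent $\bx,\by\in X(\K)^{r_n}$. The term $o(1)$ is independent of $\K$, $\bx$ and $\by$.
\end{proposition}

\begin{proof}
Take $n$ such that $l=\varepsilon n$ is an integer. Put $W=H^0(X,nL-lM)$ and $q_n=r_n-\dim W$. Trivialize $L$ at the points, and let $E_\bx,E_\by\colon V_n\otimes\K\to\K^{r_n}$ be the evaluation isomorphisms. For $\Theta=E_\by E_\bx^{-1}$, Cramer's rule gives
\[
\rho_{I,J}=\det\Theta_{J,I}\cdot\det(\Theta^{-1})_{I,J}.
\]

Extend scalars to $\K(Z)$ with the Gauss norm. With $(s_i)$ and $(t_i)$ the families defining $f$, put $s=\sum_iZ^is_i$ and $t=\sum_iZ^it_i$. Then $\log|(s/t)(x)|=f(x)$ for every $x\in X(\K)$. Let $P$ and $Q$ be the diagonal matrices with entries $(s/t)^l(x_i)$ and $(s/t)^l(y_i)$. For $g\in W$ we have
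\[
\Theta PE_\bx(t^lg)=\Theta E_\bx(s^lg)=E_\by(s^lg)=QE_\by(t^lg)=Q\Theta E_\bx(t^lg).
\]
Multiplication by $t^l$ is injective because $X$ is geometrically integral. So $\Theta P-Q\Theta$ has rank at most $q_n$. Lemma~\ref{lem:matrix}, with $\ell=l\osc(f)$, gives
\[
lr_n|\delta_\bx(f)-\delta_\by(f)|\leq\Delta(\bx,\by)+q_nl\osc(f).
\]
Finally, Siu's inequality for $L-\varepsilon M$ gives $\liminf q_n/r_n\leq d\vartheta\varepsilon$.
\end{proof}

\subsection{Heights of cross-ratios}

Let $\ol L$ be relatively ample. Put $c_\omega=r_n!$ if $\omega$ is archimedean, and $c_\omega=1$ otherwise. For $\bx\in X(K')^{r_n}$ and $w$ above $\omega\in\Omega$, define the \emph{defect}
\[
D_w(\bx)=\log\bigl(c_\omega\|e_1\wedge\dots\wedge e_{r_n}\|_\omega\bigr)-\log\|\det(\bx)\|_w.
\]
Expanding the determinant in any basis with the same exterior product shows that $D_w(\bx)\in[0,\infty]$.

\begin{proposition}\label{prop:global}
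Let $\bx,\by\in X(\ol K)^{r_n}$ be unisolvent tuples of points of height at most $h_{\ol L}(X)+\eta$. Then
\begin{equation}\label{eq:defect}
\int_\Omega\E_{w|\omega}D_w(\bx)\,\nu(d\omega)\leq nr_n(\eta+o(1)).
\end{equation}
If $v$ is controlled with constant $C$, and $\Delta_w$ denotes $\Delta$ computed with $|\cdot|_w$, then
\begin{equation}\label{eq:Delta}
\E_{w|v}\Delta_w(\bx,\by)\leq2C\,nr_n(\eta+o(1)).
\end{equation}
The terms $o(1)$ are independent of the tuples.
\end{proposition}

\begin{proof}
The left-hand side of \eqref{eq:defect} equals
\[
\kappa\log r_n!+\int_\Omega\log\|e_1\wedge\dots\wedge e_{r_n}\|_\omega\,\nu(d\omega)+n\sum_ih_{\ol L}(x_i).
\]
Since $\log r_n!=o(nr_n)$, the bound follows from \eqref{eq:HS}.

For $w$ above a point of $\Omega$,
\[
\log|\rho_{I,J}|_w=D_w(\bx)+D_w(\by)-D_w(\bx')-D_w(\by')\leq D_w(\bx)+D_w(\by).
\]
So the tuple $\rho$ of all cross-ratios has $h(\rho)\leq2nr_n(\eta+o(1))$. It has at most $4^{r_n}$ entries, and $\lambda_\rho(v)=\E_{w|v}\Delta_w(\bx,\by)$. Now \eqref{eq:Delta} follows from Lemma~\ref{lem:liou}.
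\end{proof}

\section{Equidistribution theorem in the controlled case}\label{sec:equi}

\subsection{Convergence of Galois orbits}

\begin{theorem}\label{thm:quant}
Let $\ol L$ be a relatively ample adelic $\Q$-line bundle on a projective variety $X$ of dimension $d$, and let $v$ be controlled with constant $C$. Let $f$ be elementary of type $M$, and put $\vartheta=(L^{d-1}\cdot M)/L^d$. Let $\eta\geq0$, and let $(x_m)$ and $(y_m)$ be generic nets whose heights have upper limit at most $h_{\ol L}(X)+\eta$. Then
\[
\limsup_m\mu_{x_m,v}(f)-\liminf_m\mu_{y_m,v}(f)\leq\sqrt{8dC\vartheta\eta\osc(f)}.
\]
\end{theorem}

\begin{proof}
The product $\vartheta\eta$ is unchanged when $\ol L$ is replaced by a multiple, so we may assume that $L$ is a line bundle. Take $\eta'>\eta$, $\alpha<\limsup\mu_{x_m,v}(f)$ and $\beta>\liminf\mu_{y_m,v}(f)$.

The indices $m$ with $\mu_{x_m,v}(f)>\alpha$ and $h_{\ol L}(x_m)<h_{\ol L}(X)+\eta'$ form a cofinal set. For each $n$ we can therefore choose a unisolvent tuple $\bx$ among the corresponding points. In the same way, choose a unisolvent tuple $\by$ among the $y_m$ with $\mu_{y_m,v}(f)<\beta$ and the same height bound. Then
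\[
\E_{w|v}\delta_\bx(f)=\frac1{r_n}\sum_i\mu_{x_i,v}(f)>\alpha,\qquad \E_{w|v}\delta_\by(f)<\beta.
\]
Average the inequality of Proposition~\ref{prop:local} over $w|v$, insert \eqref{eq:Delta}, and let $n\to\infty$. This gives
\[
\alpha-\beta\leq\frac{2C\eta'}{\varepsilon}+d\vartheta\varepsilon\osc(f)\qquad\text{for all }\varepsilon\in\Q_{>0}.
\]
The infimum over $\varepsilon$ is $\sqrt{8dC\vartheta\eta'\osc(f)}$. As $\eta'$, $\alpha$ and $\beta$ were arbitrary, the theorem follows.
\end{proof}

\begin{theorem}\label{thm:exist}
Let $U$ and $\ol L$ be as in Definition~\ref{def:small}, and let $v$ be controlled. For every generic small net $(x_m)$, the measures $\mu_{x_m,v}$ converge weakly on $X_{0,v}^\an$. The limit $\mu_v$ does not depend on the net, and $\mu_v(U_v^\an)=1$.
\end{theorem}

\begin{proof}
Let $(x_m)$ and $(y_m)$ be generic small nets, possibly equal. We may assume that $\lim h_{\ol L}(x_m)\geq\lim h_{\ol L}(y_m)$. Let $(\ol L_j)$ be an approximation witnessing that $(x_m)$ is small. For each $j$, both nets eventually lift to generic nets in $X_j$.

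By Lemma~\ref{lem:bounded}, $h_A$ is eventually bounded on both nets. By condition (b), there are therefore $\eta_j>0$ with $\eta_j\to0$ such that
\begin{equation}\label{eq:etaj}
\limsup_mh_{\ol L_j}(x_m)<h_{\ol L_j}(X_j)+\eta_j,
\end{equation}
and likewise for $(y_m)$.

Let $f$ be elementary of type $eA$ on $X_{0,v}^\an$. Apply Theorem~\ref{thm:quant} to its pull-back to $X_j$, with the two nets in either order. The bound is at most $\sqrt{8dCe\theta_j\eta_j\osc(f)}$, which tends to $0$ by condition (a). Hence $\mu_{x_m,v}(f)$ and $\mu_{y_m,v}(f)$ converge to the same limit. By Lemma~\ref{lem:dense}, this holds for all continuous $f$. It defines a Radon probability measure $\mu_v$ on $X_{0,v}^\an$.

Let $z_0,\dots,z_N$ be the coordinates on $\P^N$. Choose a form $s$, of some degree $e$, which vanishes on $X_0\setminus U$ but not on $X_0$. Put $g=\log\max_i\{1,|z_i^e/s|_v\}$ and $\bb(x)=((z_i^e/s)(x))_i$. The product formula gives $h(\bb(x))\leq e\,h_A(x)+O(1)$. By Lemma~\ref{lem:liou}, the numbers $\mu_{x_m,v}(g)=\lambda_{\bb(x_m)}(v)$ are eventually bounded. So $\mu_v(\min\{g,R\})$ is bounded independently of $R>0$. Since $g\geq0$, and $g=\infty$ outside $U_v^\an$, we obtain $\mu_v(U_v^\an)=1$.
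\end{proof}

\subsection{The limit measure}

Let $L$ be ample on a projective variety $X$, with a continuous semipositive metric at $v$. For $w$ above $v$ put
\[
D_w^*(\bx)=\log\|\det\|_{\sup,v}-\log\|\det(\bx)\|_w.
\]

\begin{lemma}\label{lem:crit}
Let $(x_m)$ be a generic net and $\beta\geq0$. Assume that
\begin{equation}\label{eq:crit}
\E_{w|v}D^*_w(\bx)\leq nr_n(\beta+o(1))
\end{equation}
uniformly for the unisolvent tuples $\bx$ taken from a fixed tail of the net. Then, for $f$ elementary of type $M$ and $\vartheta=(L^{d-1}\cdot M)/L^d$,
\[
\limsup_m|\mu_{x_m,v}(f)-\mu_{\ol L,v}(f)|\leq2\sqrt{d\vartheta\beta\osc(f)}.
\]
\end{lemma}

\begin{proof}
Let $\alpha<\limsup\mu_{x_m,v}(f)$. Choose a unisolvent tuple $\bx$ in the given tail, consisting of points with $\mu_{x_i,v}(f)>\alpha$. Let $\by_n\in(X^{r_n})_v^\an$ maximize $\|\det\|_v$. We regard $\by_n$ as a unisolvent tuple over an algebraic closure $\K$ of its completed residue field.

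Each $w|v$ is induced by a $K$-embedding $K'\to\K$. For this embedding, the maximality of $\by_n$ gives $\Delta(\bx,\by_n)\leq D_w^*(\bx)$. Average Proposition~\ref{prop:local} over $w$ and let $n\to\infty$. Since Fekete points equidistribute,
\[
\alpha-\mu_{\ol L,v}(f)\leq\beta/\varepsilon+d\vartheta\varepsilon\osc(f).
\]
Take the infimum over $\varepsilon$, and repeat the argument for $-f$.
\end{proof}

\begin{theorem}\label{thm:limit}
Let $v$ be controlled and let $(x_m)$ be a generic net.
\begin{enumerate}
\item In the situation of Theorem~\ref{thm:exist}, if $v\in\Omega$ has positive mass, then $\mu_v=c_1(\ol L_v)^d/\deg_{\widetilde L}(U)$.
\item In the function field case, let $\ol L$ be relatively ample on a projective variety $X$, and assume \eqref{eq:small}. Let $\xi\in T$ be the centre of $v$. Suppose that the metrics at all $\omega\in\Omega_\xi$ are induced by an ample line bundle $\mathcal L$ on a flat projective model $\mathcal X$ of $X$ over $\OO_{T,\xi}$. Give $L$ the metric at $v$ induced by $\mathcal L$. Then $\mu_{x_m,v}\to\mu_{\ol L,v}$.
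\item Let $\varphi$ be an endomorphism of a projective variety $X$ with $\varphi^*L\simeq qL$, where $L$ is ample and $q\geq2$. If the canonical heights of the $x_m$ tend to $0$, then $\mu_{x_m,v}$ converges to the canonical measure of $\varphi$ at $v$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:dense}, it suffices to test against elementary functions.

(1) On $X_j$ we have $D_w^*\leq D_w$ for $w|v$, again by expanding the determinant. All defects are non-negative. So \eqref{eq:defect} and \eqref{eq:etaj} give \eqref{eq:crit} with $\beta=\eta_j/\nu(v)$, after clearing denominators in $\ol L_j$ as before. For $f$ of type $eA$, Lemma~\ref{lem:crit} yields
\[
|\mu_v(f)-\mu_{\ol L_j,v}(f)|\leq2\sqrt{de\theta_j\eta_j\osc(f)/\nu(v)}.
\]
The right-hand side tends to $0$, and we conclude by condition (c).

(2) By flatness, for large $n$ the module $H^0(\mathcal X,n\mathcal L)$ is free over $\OO_{T,\xi}$ and generates $n\mathcal L$. We take $(e_a)$ to be a basis of it. For a unisolvent tuple $\bx$, let $\bb$ be the tuple of all scalars
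\[
\frac{e_{a_1}(x_1)\cdots e_{a_{r_n}}(x_{r_n})}{\det(\bx)},\qquad 1\leq a_1,\dots,a_{r_n}\leq r_n.
\]
Let $w$ lie above $v$ or above a point of $\Omega_\xi$. Then $\max_a\|e_a\|_w=1$ everywhere. So $\|\det\|_w\leq1$ everywhere, and the largest entry of $\bb$ has absolute value $\|\det(\bx)\|_w^{-1}\geq1$. Lemmas~\ref{lem:local} and~\ref{lem:liou} give a constant $C'$ such that
\[
\E_{w|v}D_w^*(\bx)\leq\lambda_\bb(v)\leq C'\sum_{\omega\in\Omega_\xi}\nu(\omega)\Bigl(\E_{w|\omega}D_w(\bx)-\log\|e_1\wedge\dots\wedge e_{r_n}\|_\omega\Bigr).
\]

For all but finitely many $\omega\in\Omega_\xi$, the fibre of $\mathcal X$ at $\omega$ is reduced. The supremum norm is then the lattice norm of $(e_a)$ \cite[Lemma~6.3]{BE21}, and the last logarithm vanishes. For each remaining $\omega$, the two norms differ by a factor bounded independently of $n$, because the integral closure of the model in its generic fibre is finite over it. So the logarithms contribute $O(r_n)$ in total.

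By \eqref{eq:defect}, condition \eqref{eq:crit} holds with $\beta=C'\eta$ for every $\eta>0$. Apply Lemma~\ref{lem:crit}.

(3) Replacing $L$ by a multiple, we embed $X\subset\P^N$ with $L=\OO(1)|_X$. The naive height differs from the canonical height by at most a constant $c$. Fix $j$, and let $z_0,\dots,z_N$ be the pull-backs of the coordinates under $\varphi^j$. They generate $L'=q^jL$. At every absolute value of $K$, give $L'$ the metric with $\max_i\|z_i\|=1$. Then $h_{\ol L'}(x_m)\leq c+1$ eventually.

We now use the notation of~\ref{art:proj} for $L'$. The section ring of $L'$ is a finite module over $K[z_0,\dots,z_N]$. So we can choose each $e_a$ to be a monomial in the $z_i$ times one of finitely many fixed sections. Then
\[
\log\|\det\|_{\sup,v}=O(r_n)\ \text{from above},\qquad \log\|\det\|_{\sup,\omega}\leq r_n\gamma(\omega)+\log c_\omega,
\]
where $\gamma\geq0$ is integrable and independent of $n$.

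Let $\bb$ be the tuple of the $(N+1)^{r_n}$ scalars $z_{i_1}^n(x_1)\cdots z_{i_{r_n}}^n(x_{r_n})/\det(\bx)$. At every $w$, its largest entry has absolute value $\|\det(\bx)\|_w^{-1}$. Therefore
\[
h(\bb)\leq n\sum_ih_{\ol L'}(x_i)+o(nr_n),\qquad\E_{w|v}D_w^*(\bx)\leq\lambda_\bb(v)+O(r_n).
\]
By Lemma~\ref{lem:liou}, condition \eqref{eq:crit} holds for $\ol L'$ with $\beta=C(c+1)$. The ratio $\vartheta$ for $L'$ is $q^{-j}$ times the ratio for $L$. Lemma~\ref{lem:crit} gives
\[
\limsup_m|\mu_{x_m,v}(f)-\mu_{\ol L',v}(f)|=O(q^{-j/2}).
\]
As $j\to\infty$, the measures $\mu_{\ol L',v}$ converge to the canonical measure.
\end{proof}

Flatness cannot be omitted in (2).

\begin{example}\label{ex:nonflat}
Let $T=\P^2_k$, $H=\OO(1)$, $K=k(s,t)$ and $X=\P^1_K$. Let $\ol L$ be the pull-back of the standard metrized $\OO(1)$ under $z\mapsto[1:s:t:sz:tz]$. It is a nef adelic line bundle in the sense of \cite{YZ26}, so it has a metric at every valuation of $K/k$.

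At each $\omega\in\Omega$ we have $\max\{|s|_\omega,|t|_\omega\}\geq1$, so the Green function of $\ol L$ is $\log^+|z|_\omega$ plus a constant. Hence a sequence of distinct roots of unity is generic and satisfies \eqref{eq:small}. Let $v$ be the order of vanishing at $s=t=0$. At $v$, the Galois orbits converge to the Dirac mass at the Gauss point. But the Green function at $v$ is $\log^+(|z|_v/e)$, so $c_1(\ol L_v)$ is the Dirac mass at the point of the disc of radius $e$.
\end{example}

\section{Failure of equidistribution in the uncontrolled case}\label{sec:fail}

In this section, adelic line bundles are those of Yuan--Zhang \cite{YZ26}. The vector-valued height $\mathfrak h_{\ol L}(x)$ is the norm to $K$ of $\ol L|_x$, divided by the degree of $x$. If $\ol L$ extends $\OO(1)$ on $\P^1$, then $\mathfrak h_{\ol L}(\P^1)$ is half the Deligne pairing $\langle\ol L,\ol L\rangle$.

\subsection{Points of height zero}

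We use the notation of Example~\ref{ex:fg}. Let $v$ be an absolute value of $K$, possibly archimedean, and trivial on $k$ if $k$ is a field. Assume that $v$ is not controlled.

Choose an effective divisor $\ol E$ representing a positive multiple of $\ol H$. If $k=\Z$, we require its Green function to be at least $\log2$. Let $\mathcal V$ be the complement of its support in $T$, and let $g$ be the induced Green function on the Berkovich space $\mathcal V^\an$ over $k$. Then $g\geq\log^+|2|$ everywhere, and $v$ is a point of $\mathcal V^\an$.

\begin{lemma}\label{lem:tiny}
For every $\varepsilon>0$ there are an integer $N\geq4$ and a non-zero $a\in\OO(\mathcal V)$ such that $\log|a|\leq Ng$ on $\mathcal V^\an$ and $|a|_v\leq\varepsilon^N$.
\end{lemma}

\begin{proof}
Let $R>0$. There is $b\in K^\times$ with $\log^+|b|_v>Rh(b)$. Replacing $b$ by a power, we may assume that $\log^+|b|_v>R(h(b)+1)$. By Siu's inequality, $l\ol E-\ol P_b$ is big for some positive integer $l\leq c(h(b)+1)$, where $c$ does not depend on $b$. So there are $i\geq4$ and $a\in K^\times$ with
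\[
\widehat{\mathrm{div}}(a)+il\ol E\geq i\ol P_b\geq0.
\]
Put $N=il$. Since $T$ is normal, $a\in\OO(\mathcal V)$ and $\log|a|\leq Ng$. Evaluating the Green functions at $v$ gives
\[
\log|a|_v\leq Ng(v)-i\log^+|b|_v\leq N\bigl(g(v)-R/c\bigr).
\]
It remains to take $R$ large.
\end{proof}

The counterexample of \cite{GSYY26} is built from roots of elements that are unusually small or large at $v$, and these roots have positive height. We insert the elements of Lemma~\ref{lem:tiny} into an infinite composition of polynomials, which makes the heights vanish.

\begin{theorem}\label{thm:zero}
There are a nef adelic line bundle $\ol L$ on $\P^1_K$ extending $\OO(1)$, with $\mathfrak h_{\ol L}(\P^1)=0$, and a generic sequence $(x_m)$ with $\mathfrak h_{\ol L}(x_m)=0$ for all $m$, such that $\mu_{x_m,v}$ does not converge.
\end{theorem}

\begin{proof}
\textbf{Step 1.} \emph{The polynomials.}
Put $F_0(z)=z$. We define inductively
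\[
f_n(z)=z^{N_n}-a_nz(z-1),\qquad F_n=f_n\circ F_{n-1},
\]
so that all roots of $F_n$ in $\ol{K_v}$ satisfy $|z|_v<1/4$. Given $F_{n-1}$, choose $0<\varepsilon<1/2$ such that $|F_{n-1}(z)|_v>\varepsilon$ whenever $|z|_v\geq1/4$. Take $N_n$ and $a_n$ from Lemma~\ref{lem:tiny}.

A non-zero root of $f_n$ satisfies $z^{N_n-1}=a_n(z-1)$. As $2|a_n|_v<1$, this forces $|z|_v<1$. Then $|z|_v^{N_n-1}\leq2\varepsilon^{N_n}$, so $|z|_v\leq\varepsilon$. Hence the roots of $F_n$ satisfy $|z|_v<1/4$, as required. The polynomial $F_n\in\OO(\mathcal V)[z]$ is monic of degree $d_n=N_1\cdots N_n\geq4^n$.

\smallskip\noindent
\textbf{Step 2.} \emph{The line bundle.}
Consider any valued field, and put $\sigma=\max\{1,|2|\}$, so that $|x+y|\leq\sigma\max\{|x|,|y|\}$. Let $f=z^N-az(z-1)$ with $N\geq4$. We have
\[
|f(z)|\leq\sigma^2\max\{1,|a|\}\max\{1,|z|\}^N.
\]
Conversely, if $|z|\geq1$, then either $|z|^N\leq\sigma|f(z)|$ or $|z|^{N-2}\leq\sigma^2|a|$. In the second case $|z|^N\leq(\sigma^2|a|)^2$. Altogether,
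\[
\bigl|\log^+|f(z)|-N\log^+|z|\bigr|\leq2\log^+|a|+4\log\sigma.
\]
So the functions $G_n=d_n^{-1}\log^+|F_n|$ satisfy, over all of $\mathcal V^\an$,
\[
|G_n-G_{n-1}|\leq\frac{2N_n+4}{d_n}\,g\leq3\cdot4^{1-n}g.
\]

Let $\ol{\OO}(1)$ be the standard nef bundle on $\P^1_k$, with Green function $\log^+|z|$. Since $F_n$ is monic, it defines a morphism $\P^1_{\mathcal V}\to\P^1_k$. Then $\ol L_n=d_n^{-1}F_n^*\ol\OO(1)$ is a nef model adelic line bundle on $\P^1_{\mathcal V}$. It extends $\OO([\infty])$ and has Green function $G_n$. The last estimate says that $(\ol L_n)$ is a Cauchy sequence for the boundary topology. Its limit $\ol L$ is a nef adelic line bundle.

\smallskip\noindent
\textbf{Step 3.} \emph{The heights.}
Every $f_i$ fixes $0$ and $1$. If $F_n(x)\in\{0,1\}$, it follows that $G_i(x)=0$ at all absolute values, for all $i\geq n$. Hence $\ol L|_x$ is trivial and $\mathfrak h_{\ol L}(x)=0$.

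Write $z=Z_1/Z_0$, and let $\widetilde F_n$ be the homogenization of $F_n$. For the metric of $d_n\ol L_n$ we have $\|\widetilde F_n\|=1$ at $\infty$, and $\|Z_0^{d_n}\|=1$ on the support of the curvature measure. So the section $\langle Z_0^{d_n},\widetilde F_n\rangle$ of the Deligne pairing has norm $1$ everywhere. It equals $\langle Z_0,Z_1\rangle^{\otimes d_n^2}$, because $\widetilde F_n/Z_1^{d_n}$ takes the value $1$ at $\infty$. Thus $\langle Z_0,Z_1\rangle$ has norm $1$ for each $\ol L_n$, and hence for $\ol L$. This shows that $\mathfrak h_{\ol L}(\P^1)=0$.

\smallskip\noindent
\textbf{Step 4.} \emph{The sequence.}
The polynomial $f_n$ has a root other than $0$, because $a_n\neq0$. The polynomial $f_n-1$ has a root other than $1$. Otherwise $f_n=1+(z-1)^{N_n}$; the coefficient of $z^{N_n-1}$ would give $N_n=0$ in $K$, and the coefficient of $z$ would then give $a_n=0$.

So the Galois-stable sets $F_n^{-1}(0)$ increase strictly with $n$, and so do the sets $F_n^{-1}(1)$. Choose pairwise distinct points $x_m$, in $\bigcup_nF_n^{-1}(0)$ for odd $m$ and in $\bigcup_nF_n^{-1}(1)$ for even $m$. This sequence is generic, and its heights vanish by Step~3.

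For odd $m$, the measure $\mu_{x_m,v}$ is supported in $|z|_v<1/4$. If $|z|_v\leq1/2$, then $|F_n(z)|_v\leq(3/4)^{d_n}<1$. So for even $m$, the measure is supported in $|z|_v>1/2$. Hence $\mu_{x_m,v}$ does not converge.
\end{proof}

\begin{remark}
This sequence is small for every polarization of $K$. Together with the main theorem of \cite{GSYY26}, Theorem~\ref{thm:zero} therefore shows that fully transcendental valuations are controlled. So Theorem~\ref{A} applies to them.
\end{remark}

\subsection{Preperiodic points}

Let $k=\ol{\mathbb F}_p$ and $K=k(s,t)$, and let $q\geq3$ be a power of $p$. The map
\[
\varphi(y,z)=(y^q-y,\ z^q+sy+ty^2)
\]
has leading homogeneous part $(y^q,z^q)$. It therefore extends to an endomorphism of $\P^2$ over $k[s,t]$, with $\varphi^*\OO(1)=\OO(q)$.

\begin{theorem}\label{thm:prep}
There are a discrete valuation $v$ of $K$ and a generic sequence $(x_n)$ of preperiodic points of $\varphi$ such that $\mu_{x_n,v}$ does not converge to the canonical measure of $\varphi$ at $v$.
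\end{theorem}

\begin{proof}
\textbf{Step 1.} \emph{The points.}
Let $(y_j)_{j\geq0}$ be any sequence in $k$ with $y_0=0$, $y_1=1$ and $y_{j+1}^q-y_{j+1}=y_j$. Its terms are distinct, because $y_j$ first reaches $0$ after exactly $j$ iterations of $y\mapsto y^q-y$. Put
\[
\Phi_n=\sum_{j=1}^n(sy_j+ty_j^2)^{q^{j-1}},\qquad z_n=(-\Phi_n)^{1/q^n},\qquad x_n=(y_n,z_n).
\]
Raising to the power $q^{n-1}$ shows that $z_n^q+sy_n+ty_n^2=z_{n-1}$. So $\varphi(x_n)=x_{n-1}$. As $x_0=(0,0)$ is fixed, all $x_n$ are preperiodic.

For $n\geq1$ we have $\partial\Phi_n/\partial s=1$. So $\Phi_n$ is not a $p$-th power in $K$, and $z_n$ has degree $q^n$ over $K$. Let $P\in K[y,z]$ be non-zero. For large $n$, the polynomial $P(y_n,z)\in K[z]$ is non-zero and has degree less than $q^n$. Hence $P(x_n)\neq0$, and $(x_n)$ is generic.

\smallskip\noindent
\textbf{Step 2.} \emph{The valuation.}
The limit $\Phi=\lim_n\Phi_n\in k[[s,t]]$ has linear part $s+t$. So there is a unique $\tau\in sk[[s]]$ with $\Phi(s,\tau)=0$, and $\tau=-s+O(s^2)$. We claim that $(y_j)$ can be chosen so that $\tau$ is transcendental over $k(s)$.

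For each $c\in k$, the equation $y^q-y=c$ has $q\geq3$ distinct roots. Select two of them at which $y-y^2$ takes different values. There are uncountably many sequences in which every $y_j$ with $j\geq2$ is one of the two roots selected for $c=y_{j-1}$.

Suppose that two such sequences $(y_j)$ and $(y'_j)$ first differ at the index $j$, and let $\Phi$ and $\Phi'$ be their series. After substituting $t=\tau$, the coefficient of $s^{q^{j-1}}$ in $\Phi-\Phi'$ is
\[
\bigl((y_j-y_j^2)-(y_j'-y_j'^2)\bigr)^{q^{j-1}}\neq0.
\]
So the two sequences give different series $\tau$. Only countably many series are algebraic over the countable field $k(s)$, which proves the claim.

Fix such a sequence. Then $t\mapsto\tau$ embeds $K$ in $k((s))$, and we let $|\cdot|_v=e^{-\ord_s(\cdot)}$.

\smallskip\noindent
\textbf{Step 3.} \emph{The measures.}
Since $\Phi(s,\tau)=0$, we have
\[
\Phi_n(s,\tau)=-\sum_{j>n}(sy_j+\tau y_j^2)^{q^{j-1}},
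\]
and this series has order at least $q^n$. Hence $|z_n|_v\leq e^{-1}$. All the measures $\mu_{x_n,v}$ are thus supported in the compact set $\{|y|_v\leq1,\ |z|_v\leq e^{-1}\}$.

On the other hand, $|s|_v\leq1$ and $|t|_v\leq1$, so $\varphi$ has good reduction at $v$. Its canonical measure is the Dirac mass at the Gauss point, where $|z|_v=1$. This point lies outside the compact set above.
\end{proof}

\end{document}
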